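# Optimal confidence regions for filaments under Gaussian noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $n$ points from an unknown $r$-dimensional $C^\beta$ filament network in $\mathbb R^d$, each perturbed by Gaussian noise of unknown size $\sigma$. Existing confidence regions target the density ridge, a biased surrogate for the network. We construct a confidence region for the network itself, crossings included. Its width is of order $h^\beta$, where
$$\frac{nh^r}{\log n}=\Big(1+\frac{\sigma^2}{h^{2\beta}}\Big)\Big(1+\frac{\sigma^2}{h}\Big)^{1/h}.$$
We prove that no estimator does better, even when $\sigma$ is known and there are no crossings. This determines, up to constants, the minimax rate of manifold estimation under Gaussian noise at every noise level from zero to constant size.

## 1. Introduction

Density ridges are a standard model for filaments such as fault lines, roads and the cosmic web. Chen, Genovese and Wasserman [5] and Qiao [14, 15] constructed confidence regions for them. The basic generative model behind this work is
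$$Y_i=X_i+\sigma Z_i,\qquad i=1,\dots,n. \tag{1}$$
Here the $X_i$ have a law $\mu$ supported on an $r$-dimensional set $M\subset\mathbb R^d$, the $Z_i$ are standard Gaussian vectors, and all variables are independent.

Genovese, Perone-Pacifico, Verdinelli and Wasserman [9] write that they "would ideally like to estimate $M$", and they use the ridge as a surrogate. The surrogate is biased. If $M$ is a circle, the ridge is a smaller circle, so a confidence region that shrinks to the ridge eventually misses $M$. Estimated ridges also break apart at crossings [15].

We answer the underlying question: how thin can a confidence region for $M$ itself be? To my knowledge, even the optimal rate for estimating a single smooth manifold in model (1) has been open since [8].

### Model

Fix integers $1\le r<d$ and $k\ge1$, a real $\beta>1$, and positive constants $L,\rho,\theta,a,b,\sigma_*$. Put $\ell=\lceil\beta\rceil-1$.

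A *sheet* is a rigid image of the graph of a function $g:\mathbb R^r\to\mathbb R^{d-r}$ whose derivatives of orders $1,\dots,\ell$ are bounded by $L$, and whose $\ell$th derivatives are $(\beta-\ell)$-Hölder with constant $L$. Each sheet carries a measure whose density with respect to surface measure lies in $[a,b]$. This density need not be continuous.

Let $\mathcal P$ be the set of probability measures $\mu$, with support $M$ in the closed unit ball, such that for each $x\in M$:

- on the open ball $B(x,\rho)$, the measure $\mu$ is the sum of the measures of at most $k$ sheets;
- points $y,y'\in B(x,\rho)$ on two different sheets satisfy $|y-y'|+\|\Pi-\Pi'\|\ge\theta$, where $\Pi,\Pi'$ are the orthogonal projections onto the respective tangent spaces.

Thus sheets may cross but may not be tangent. For $k=1$ this is the usual class of closed $C^\beta$ submanifolds. For $k=1$ and $\beta=2$ it corresponds to manifolds with reach bounded below.

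### Results

Write $M\oplus t$ for the closed $t$-neighbourhood of $M$, and $d_H$ for Hausdorff distance. Let $h_n(\sigma)$ be the unique positive solution of
$$\frac{nh^r}{\log n}=\Big(1+\frac{\sigma^2}{h^{2\beta}}\Big)\Big(1+\frac{\sigma^2}{h}\Big)^{1/h}. \tag{2}$$

**Theorem 1.** There are $c,C,n_0>0$, depending only on the model constants, such that the following hold for all $n\ge n_0$.

**(a)** There is a closed set $\widehat C$, computed from the data without knowledge of $\sigma$, such that for all $\mu\in\mathcal P$ and $\sigma\in[0,\sigma_*]$,
$$\mathbb P\big(M\subset\widehat C\subset M\oplus Ch_n(\sigma)^\beta\big)\ge1-n^{-\beta}.$$

**(b)** Suppose $L,b$ are large enough and $\rho,a$ small enough, depending on $r,d,\beta$. For every $\sigma\in[0,\sigma_*]$ and every estimator $\widehat M$, which may depend on $\sigma$,
$$\sup_{\mu\in\mathcal P}\mathbb P\big(d_H(\widehat M,M)>ch_n(\sigma)^\beta\big)\ge\tfrac13 .$$
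This holds already for $k=1$.

By (b), a confidence region of level $1-\alpha$ must, for some $\mu$, extend beyond $M\oplus ch_n(\sigma)^\beta$ with probability at least $1/3-\alpha$. Since $h_n\ge1/n$, the theorem also gives
$$\inf_{\widehat M}\sup_{\mu\in\mathcal P}\mathbb E\,d_H(\widehat M,M)\asymp h_n(\sigma)^\beta\qquad\text{uniformly in }\sigma\in[0,\sigma_*].$$
With $n_*=n/\log n$, there are four regimes.

| Noise level | Minimax rate |
|---|---|
| $\sigma\le n_*^{-\beta/r}$ | $n_*^{-\beta/r}$ |
| $n_*^{-\beta/r}\le\sigma\le n_*^{-1/(2\beta+r-2)}$ | $(\sigma^2/n_*)^{\beta/(2\beta+r)}$ |
| $n_*^{-1/(2\beta+r-2)}\le\sigma\le(\log n)^{-1/2}$ | $\big(\sigma^2/\log(e\,n_*\sigma^{2\beta+r-2})\big)^{\beta/2}$ |
| $(\log n)^{-1/2}\le\sigma\le\sigma_*$ | $\big(\log(1+\sigma^2\log n)/\log n\big)^\beta$ |

For fixed $\sigma>0$ the rate is $(\log\log n/\log n)^\beta$. This is faster than the well-known lower bound $1/\log n$ of [8], whose proof uses unbounded manifolds. Our method covers that setting too.

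**Theorem 2.** Let $\sigma>0$ be fixed and known. Let $\mu$ be a probability measure on $\mathbb R^d$ with possibly unbounded support $M$, satisfying the two local conditions above at every $x\in M\cap B(0,2)$. There is a region $\widehat C$ such that, for $n\ge n_0$ and all such $\mu$,
$$\mathbb P\big(M\cap B(0,1)\subset\widehat C\subset M\oplus C(\log n)^{-\beta/2}\big)\ge1-n^{-\beta}.$$

The two manifolds in the lower bound of [8] satisfy these hypotheses with $\beta=2$ and suitable constants, and they are $c/\log n$ apart near the origin. So Theorem 2 closes the gap in [8] in the interior of the observation window.

### Best previous results

**No noise.** For embedded manifolds, the upper bound in the first row is due to [8] for $\beta=2$ and to Aamari and Levrard [1] for higher smoothness. Kim and Zhou [10] proved the matching lower bound for $\beta=2$.

**Bounded noise.** Rates with the exponent of the second row were obtained for bounded, nearly orthogonal noise by Puchkin and Spokoiny [13], and for uniform sampling from a tube by Aizenbud and Sober [2].

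**Small Gaussian noise.** The ridge is within $O(\sigma^2\log(1/\sigma))$ of $M$ [9]. Fefferman, Ivanov, Lassas and Narayanan [6] reach error $O(\sigma^2)$. Yao, Su, Li and Yau [18] reach $O(\sigma^2\log(1/\sigma))$ with $n\asymp\sigma^{-r-3}$; see also [19]. For $\beta=2$, Theorem 1 shows that the sample size needed for error of order $\sigma^2$ is exactly of order $\sigma^{-r-2}\log(1/\sigma)$. It also shows that $\sigma^2$ is not a barrier.

**Fixed Gaussian noise.** For possibly unbounded manifolds, [8] proves the lower bound $1/\log n$ and the upper bound $(\log n)^{-1/2+\epsilon}$. For compact manifolds satisfying an exposedness condition, [7] gives error about $(\log n)^{-1/2}$. Capitao-Miniconi, Gassiat and Lehéricy [4] obtain $(\log\log n)^{O(1)}/\log n$ for a class of compact supports, without smoothness and with unknown noise law.

### Method and scope

As in [14], we describe the target locally by $d-r$ equations and test those equations. Here the equations are polynomial, as in [1], and we test them against localized moments of $\mu$. The localizing weight is itself a polynomial, of degree about $1/h$. These moments therefore have exactly unbiased estimators, and one variance bound covers all four regimes. Crossings are handled by multiplying by polynomials that nearly vanish on the other sheets.

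We borrow unbiased estimation by imaginary noise [16], median of means [12], and Lindsay's idea of finding $\sigma$ from the failure of moment positivity [11]. The scale $\log\log n/\log n$ is known from Gaussian mixtures [17].

Our constants depend on $d$; we do not address the high-dimensional questions of [6, 7]. The region uses the model constants, and its coverage is conservative.

## 2. Conventions and local geometry

Constants $c,C>0$ depend only on the model and may change from line to line. Numbered constants are fixed. Throughout, $n$ is large.

For a polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients. On polynomials of bounded degree all norms are equivalent, and by compactness
$$c\|P\|\|Q\|\le\|PQ\|\le\|P\|\|Q\|.$$
Put $\tau=\min(\beta-1,1)$ and $\langle\xi\rangle=1+|\xi|$. The symbol $\langle\xi\rangle^*$ denotes a power of $\langle\xi\rangle$ whose exponent depends only on $\beta$ and $k$.

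### The bandwidth

Define
$$\Lambda(h,\sigma)=h^{-1}\log(1+\sigma^2/h),\qquad \Phi(h,\sigma)=h^{-r}(1+\sigma^2h^{-2\beta})e^{\Lambda(h,\sigma)}.$$
Equation (2) reads $\Phi=n_*$. The function $\Phi$ decreases in $h$ and increases in $\sigma$. For $A\ge1$ and $h\le1$,
$$\Lambda(Ah,\sigma)\le\Lambda(h,\sigma)/A,\qquad \log(1+\sigma^2/h^2)\le\Lambda(h,\sigma)\le\sigma^2/h^2. \tag{3}$$

The table follows by substitution. In its first two rows $\Lambda$ is bounded. In the third, $\Lambda\asymp\sigma^2/h^2$ and (2) becomes $(\sigma/h)^{2\beta+r}e^\Lambda\asymp n_*\sigma^{2\beta+r-2}$. In the fourth, (2) becomes $\Lambda\asymp\log n$.

We have $h_n(\sigma)\ge n_*^{-1/r}$, and $h_n(\sigma)\to0$ uniformly in $\sigma\le\sigma_*$. Since $\Phi(A^2h,A\sigma)\le\Phi(h,\sigma)$, we also have $h_n(A\sigma)\le A^2h_n(\sigma)$. Together with the first row of the table, this gives
$$\bar\sigma\le C\max(\sigma,n_*^{-\beta/r})\quad\Longrightarrow\quad h_n(\bar\sigma)\le C'h_n(\sigma). \tag{4}$$

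Until Section 5.2, suppose we are given a deterministic $\bar\sigma\in[\sigma,\sigma_*]$. Set
$$h=Ah_n(\bar\sigma),\qquad \delta=h^{\beta-1},\qquad \Lambda=\Lambda(h,\bar\sigma).$$
The large constant $A$ is chosen in Section 4. Before Section 5.2 the constants $c,C$ do not depend on $A$, although $n_0$ does. Note that $h^{\tau\ell}\le\delta\le h^\tau$.

### Charts

For $z$ in the unit ball, use the coordinate $\xi=(x-z)/h$. Let $\nu=\nu_z$ be $h^{-r}$ times the image of $\mu$. It is supported in $\{|\xi|\le2/h\}$. The model implies $\mu(B(x,t))\le Ct^r$ for all $x$ and $t$. Hence
$$\int\langle\xi\rangle^{-r-1}d\nu\le C. \tag{5}$$

Let $\xi_0\in\operatorname{supp}\nu$ and $x_0=z+h\xi_0$. In the decomposition of $\mu$ on $B(x_0,\rho)$, choose a sheet $\Gamma$ through $x_0$. Write $\nu=\nu'+\nu''$, where $\nu'$ comes from the measure of $\Gamma$ restricted to that ball. For an orthogonal matrix $\mathsf O$, the rescaled sheet is parametrized by
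$$\Psi(u)=\xi_0+\mathsf O\big(u,\ h^{-1}[g(u_0+hu)-g(u_0)]\big),\qquad u\in\mathbb R^r.$$
We call this the *chart at $\xi_0$*. Its inverse is the restriction of an affine map $\xi\mapsto u(\xi)$. The singular values of $D\Psi$ lie in $[1,C]$. In the coordinate $u$, the measure $\nu'$ has density in $[c,C]$ on $\{|u|\le1\}$.

Let $\Psi_1$ and $\Psi_\ell$ be the Taylor polynomials of $\Psi$ at $0$ of degrees $1$ and $\ell$. Their coefficients of degree $j\ge1$ are $O(h^{j-1})$. For all $u$,
$$|\Psi-\Psi_\ell|\le C\delta|u|^\beta,\qquad |\Psi-\Psi_1|\le Ch^\tau|u|^{1+\tau},\qquad \|D\Psi(u)-D\Psi(0)\|\le Ch^\tau|u|^\tau. \tag{6}$$

The next lemma isolates one sheet from the rest of the network. Put $d_0=(k-1)\ell$.

**Lemma 3.** Suppose $|\xi_0|\le R$. There is a polynomial $G$ of degree at most $d_0$ such that, with constants depending on $R$,
$$\|G\|\le1,\qquad \|G\circ\Psi_1\|\ge c,\qquad |G|\le C\delta\langle\xi\rangle^*\quad\nu''\text{-a.e.}$$

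*Proof.* Put $\rho'=\min(\rho,\theta)/2$. Consider each other sheet $\Gamma_j$ of the decomposition at distance less than $\rho'$ from $x_0$. Let $x_j$ be a point of $\Gamma_j$ nearest to $x_0$, and let $\xi_j$ be its rescaling.

The tangent projections $\Pi$ of $\Gamma$ at $x_0$ and $\Pi_j$ of $\Gamma_j$ at $x_j$ have equal rank. Therefore $\|\Pi(I-\Pi_j)\|=\|\Pi-\Pi_j\|\ge\theta/2$. Choose a unit normal $v_j$ to $\Gamma_j$ at $x_j$ with $|\Pi v_j|\ge\theta/2$, and set
$$l_j(\xi)=\frac{v_j\cdot(\xi-\xi_j)}{1+|t_j|},\qquad t_j=v_j\cdot(\xi_0-\xi_j).$$
Then $\|l_j\|\le C$. The polynomial $l_j\circ\Psi_1(u)=(t_j+v_j\cdot D\Psi(0)u)/(1+|t_j|)$ has norm at least $\min(1,\theta/2)$.

On the rescaled sheet $\Gamma_j$ we have $|\xi-\xi_j|\le2|\xi-\xi_0|$. So (6), applied to $\Gamma_j$, gives $|l_j|\le Ch^\tau\langle\xi\rangle^2$ there.

Take $G=c\prod_jl_j^\ell$. The first two claims follow, and the third holds on each of these sheets because $h^{\tau\ell}\le\delta$. The rest of $\nu''$ lies in $\{|\xi-\xi_0|\ge\rho'/h\}$. There $1\le C\delta\langle\xi\rangle^{\beta-1}$, so the third claim holds as well. ∎

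A *patch* is a polynomial map $F:\mathbb R^d\to\mathbb R^{d-r}$ of degree at most $\ell$ of the form
$$F(\xi)=J\xi+\widetilde F(\xi),\qquad JJ^\top=I,$$
where $\widetilde F$ has only terms of degree at least two and its components satisfy $\|\widetilde F_j\|\le C_1h$.

**Lemma 4.** For a suitable $C_1$, if $|\xi_0|\le\delta$, there is a patch $F$ with $|F|\le C\delta\langle\xi\rangle^*$ $\nu'$-a.e.

*Proof.* Write $\Psi_\ell(u)=\xi_0+\mathsf O(u,\pi(u))$, and let $\pi_1=D\pi(0)$. Define
$$F(\mathsf O(u,v))=(I+\pi_1\pi_1^\top)^{-1/2}(v-\pi(u)).$$
This is a patch if $C_1$ is large. By (6), $|F(\xi-\xi_0)|\le C\delta\langle\xi\rangle^\beta$ on the sheet. Finally, $|F(\xi)-F(\xi-\xi_0)|\le C\delta\langle\xi\rangle^\ell$. ∎

## 3. Estimating local moments

### A polynomial weight

Let $T_N$ be the Chebyshev polynomial of degree $N=\lceil3/h\rceil$. With $\xi\cdot\xi=\sum_j\xi_j^2$, define
$$\kappa(\xi)=\frac1{1+\xi\cdot\xi}\left(1-\frac{T_N(1-h^2\,\xi\cdot\xi/8)}{T_N(1+h^2/8)}\right),\qquad W=\kappa^m.$$
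The expression in parentheses vanishes when $\xi\cdot\xi=-1$, so $\kappa$ is a polynomial. We take $m$ even, so $W\ge0$ on $\mathbb R^d$.

We have $T_N(1+h^2/8)\ge1+N^2h^2/8>2$, and $|T_N|\le1$ on $[-1,1]$. Therefore
$$\tfrac12\le(1+|\xi|^2)\kappa(\xi)\le\tfrac32\qquad\text{for real }|\xi|\le4/h. \tag{7}$$
By (5) and (7), we can fix $m$ so large that $\int W\langle\xi\rangle^*d\nu\le C$ and $W\langle\xi\rangle^*\le C$ on $\operatorname{supp}\nu$, for all the finitely many exponents used below.

For $w\in\mathbb C^d$, put $\omega(w)=(1+h|w|)^{1/h}$. Then $1+|w|\le\omega(w)\le e^{|w|}$.

**Lemma 5.** For real $|\xi|\le2/h$ and all $w\in\mathbb C^d$,
$$|W(\xi+w)|\le CW(\xi)\,\omega(w)^C.$$

*Proof.* By Bernstein's inequality, a polynomial of degree $K$ bounded by $1$ on $[-1,1]$ is bounded by $(1+2|t|)^K$ at $t\in\mathbb C$.

The polynomials $\kappa$ and $\xi_j^2\kappa$ have degree at most $2N$. By (7), they are bounded by $3/2$ on the real cube centred at $\xi$ with half-side $1/(h\sqrt d)$. Applying Bernstein's inequality in each coordinate gives
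$$\langle\xi+w\rangle^2|\kappa(\xi+w)|\le C(1+2\sqrt d\,h|w|)^{2Nd}\le C\omega(w)^C.$$
Now use $\langle\xi\rangle\le\langle\xi+w\rangle\omega(w)$ and (7), and take the $m$th power. ∎

Let $\mathcal V$ be the space of real polynomials on $\mathbb R^d$ of degree at most $d_1=4d_0+2\ell^2$. Define the local moments
$$I(f)=\int Wf\,d\nu.$$
Their dependence on $z$ is suppressed.

**Lemma 6.**

(a) For $P\in\mathcal V$, $\ \int W^2P^2d\nu\le C\big(I(|P|)+\delta\|P\|\big)^2$.

(b) Take a chart with $|\xi_0|\le R$. Let $P\in\mathcal V$ satisfy $\|P\|\le1$ and $\|P\circ\Psi_1\|\ge c$. Then every polynomial $p$ on $\mathbb R^r$ of degree at most $\ell^2$ satisfies
$$\int WP^2(p\circ u)^2d\nu'\ge c'\|p\|^2,$$
where $c'>0$ depends on $c$ and $R$.

*Proof.* (a) Take the chart at any $\xi_0\in\operatorname{supp}\nu$. Norm equivalence for $P\circ\Psi_\ell$, followed by (6), gives
$$|P(\xi_0)|\le C\int_{|u|\le1}|P\circ\Psi_\ell|\,du\le C\int_{|u|\le1}|P\circ\Psi|\,du+C\delta\|P\|\langle\xi_0\rangle^*.$$
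For $|u|\le1$ we have $W(\Psi(u))\asymp W(\xi_0)$. Hence $W|P|\le C(I(|P|)+\delta\|P\|)$ on $\operatorname{supp}\nu$. Multiply by $W|P|$ and integrate.

(b) On $\{|u|\le1\}$ we have $W\circ\Psi\ge c$ and $|P\circ\Psi-P\circ\Psi_1|\le Ch^\tau$. The polynomial $(P\circ\Psi_1)p$ has $L^2$ norm at least $c\|p\|$ on this ball. The claim follows because $h$ is small. ∎

### The estimator

Let $Z'$ be an auxiliary standard Gaussian vector. For a candidate noise level $s\in[0,\bar\sigma]$, define
$$U_s(P;y)=h^{-r}\,\mathbb E\Big[(WP)\Big(\frac{y-z+isZ'}h\Big)\Big].$$
This is a real polynomial in $y$, and it is linear in $P$.

For every polynomial $f$ and every $\lambda\in\mathbb C$, we have $\mathbb Ef(\xi+\lambda Z)=e^{\lambda^2\Delta/2}f(\xi)$. Therefore
$$I_s(P):=\mathbb EU_s(P;Y_1)=\int e^{t\Delta/2}(WP)\,d\nu,\qquad t=\frac{\sigma^2-s^2}{h^2}. \tag{8}$$
In particular $I_\sigma=I$.

The integral in (8) is a polynomial in $t$. By Lemma 5 and $\omega(w)\le e^{|w|}$, it is bounded by $C\|P\|$ on the complex disc $|t|\le2$. Cauchy's estimates give, for $|t|\le1$,
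$$I_s(P)=I(P)+\frac t2\int\Delta(WP)\,d\nu+O(t^2\|P\|)=I(P)+O(|t|\,\|P\|). \tag{9}$$

Let $\mathcal Z$ be an $h^\beta$-net of the unit ball, contained in the ball and with at most $Ch^{-\beta d}$ points. Let
$$\mathcal S=\{s\in[0,\bar\sigma]:s^2\in h^{\beta+1}\mathbb Z\}\cup\{\bar\sigma\}.$$
Since $h\ge1/n$, we have $|\mathcal Z||\mathcal S|\le n^C$.

Split the sample into an odd number $n_b$ of blocks of size $\lfloor n/n_b\rfloor$, where $n_b$ is a large constant multiple of $\log n$, up to rounding. Let $\widehat I_s(P)$ be the median of the block averages of $U_s(P;Y_i)$.

**Proposition 7.** For every $\epsilon>0$, if $A$ is large enough, then with probability at least $1-n^{-\beta-1}$,
$$|\widehat I_s(P)-I_s(P)|\le\epsilon e^{-d\Lambda}\big(I(|P|)+\delta\|P\|\big) \tag{10}$$
for all $z\in\mathcal Z$, $s\in\mathcal S$ and $P\in\mathcal V$.

*Proof.* Put $\zeta=(\sigma Z+isZ')/h$ and $V=|(Z,Z')|$, so that $|\zeta|\le\bar\sigma V/h$. By Jensen's inequality,
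$$\mathbb EU_s(P;Y_1)^2\le h^{-r}\int\mathbb E|(WP)(\xi+\zeta)|^2d\nu(\xi).$$
We bound $W(\xi+\zeta)$ by Lemma 5, and use
$$|P(\xi+\zeta)|\le|P(\xi)|+C\|P\|\,|\zeta|\,\langle\xi\rangle^{d_1}\omega(\zeta)^{d_1}.$$
For $p\ge1$ we have $\bar\sigma V\le p\bar\sigma^2/h+hV^2/(4p)$. Thus $1+\bar\sigma V\le(1+\bar\sigma^2/h)^pe^{hV^2/(4p)}$, and so
$$\omega(\zeta)^p\le e^{p^2\Lambda}e^{V^2/4}.$$
Since $\mathbb E[(1+V^2)e^{V^2/4}]<\infty$ and $\bar\sigma/h=\delta\bar\sigma h^{-\beta}$, Lemma 6(a) yields
$$\mathbb EU_s(P;Y_1)^2\le Ch^{-r}e^{C\Lambda}(1+\bar\sigma^2h^{-2\beta})\big(I(|P|)+\delta\|P\|\big)^2. \tag{11}$$

Fix $z$ and $s$. The centred variables $U_s(P;Y_1)-I_s(P)$ form a subspace of $L^2$ of dimension at most $\dim\mathcal V$. Take an orthonormal basis, and apply Markov's inequality to the sum of its squared block averages. By Cauchy–Schwarz, with probability at least $7/8$ a given block satisfies
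$$|\text{block average}-I_s(P)|^2\le\frac{8\dim\mathcal V}{\lfloor n/n_b\rfloor}\operatorname{Var}U_s(P;Y_1)\qquad\text{for all }P\in\mathcal V.$$
By Hoeffding's inequality, more than half of the blocks do so, except with probability $e^{-n_b/4}$. The median then obeys the same bound. Take a union bound over $\mathcal Z\times\mathcal S$.

Finally, (2) and (3) give
$$C\,\frac{\log n}{n}\,h^{-r}(1+\bar\sigma^2h^{-2\beta})e^{C\Lambda}\le CA^{-r}e^{(C-A)\Lambda}.$$
For large $A$ this is at most $\epsilon^2e^{-2d\Lambda}$. ∎

## 4. Finding the noise level

Removing too much noise makes the moment of some square negative. Call $s\in\mathcal S$ *negative* if
$$\widehat I_s(P^2)<-c_1\delta$$
for some $z\in\mathcal Z$ and some $P$ with $\|P\|\le1$ and $\deg P\le d_1/2$. Let $\hat s$ be the smallest negative $s$, or $\bar\sigma$ if there is none.

**Lemma 8.** There are constants $c_1>0$ and $\epsilon\in(0,1/2]$ such that (10) implies $0\le\hat s^2-\sigma^2\le2h^{\beta+1}$.

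*Proof. Upper bound.* We may assume $\bar\sigma^2>\sigma^2+2h^{\beta+1}$. Then some $s\in\mathcal S$ has $t\in[-2\delta,-\delta]$ in (8). We show that this $s$ is negative.

Take $z\in\mathcal Z$ within $h^\beta$ of a point of $M$, and the chart at that point. Take $G$ from Lemma 3 with $R=1$, and $F$ from Lemma 4. Let $P=cGF_1$, with $c$ small enough that $\|P\|\le1$. Then $|P|\le C\delta\langle\xi\rangle^*$ $\nu$-a.e., so $I(P^2)\le C\delta^2$.

We have
$$\Delta(WP^2)=2W|\nabla P|^2+P\,(2W\Delta P+4\nabla W\cdot\nabla P+P\Delta W).$$
By Lemma 5 and Cauchy's estimates, $|\nabla W|+|\Delta W|\le CW$ on $\operatorname{supp}\nu$. So the second term integrates to $O(\delta)$.

Let $J_1$ be the first row of $J$, a unit vector. Then $\nabla(GF_1)=GJ_1+O(h^\tau\langle\xi\rangle^*)$ $\nu'$-a.e. By Lemma 6(b) with $p=1$, the first term therefore integrates to at least a positive constant.

Now (9) and (10) give $\widehat I_s(P^2)\le-c'\delta+C\delta^2+\epsilon\delta$ for some $c'>0$. Taking $c_1=c'/3$ and $\epsilon\le c_1$ makes $s$ negative.

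*Lower bound.* Let $s\le\sigma$, so that $0\le t\le\bar\sigma^2/h^2$. We claim that for every $z$ and every $P$ of degree at most $d_1/2$,
$$I_s(P^2)=\int\mathbb E(WP^2)(\xi+\sqrt tZ)\,d\nu\ge c(1+t)^{-d/2}I(P^2).$$
This is trivial for $t=0$. For $t>0$ the integrand is nonnegative, so we may restrict $w=\sqrt tZ$ to the ball of radius $\lambda=\min(1,\sqrt t)$. On that ball the density of $w$ is at least $ct^{-d/2}$, and $W(\xi+w)\ge cW(\xi)$. Norm equivalence gives $\int_{|w|\le\lambda}P(\xi+w)^2dw\ge c\lambda^dP(\xi)^2$. The claim follows.

By (3), $(1+t)^{-d/2}\ge e^{-d\Lambda}$. For $\|P\|\le1$, (10) then gives
$$\widehat I_s(P^2)\ge(c-\epsilon)e^{-d\Lambda}I(P^2)-\epsilon\delta.$$
If $\epsilon\le\min(c,c_1)$, then $s$ is not negative. ∎

Fix this $\epsilon$, and then fix $A$ by Proposition 7. Put $\widehat I=\widehat I_{\hat s}$. On the event (10), Lemma 8 and (9) give
$$|\widehat I(P)-I(P)|\le\tfrac12I(|P|)+C\delta\|P\|\qquad(z\in\mathcal Z,\ P\in\mathcal V). \tag{12}$$

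## 5. The confidence region

### 5.1 Construction, coverage and width

*Accept* a point $z\in\mathcal Z$ if there are a patch $F$ and a polynomial $G$, with $\deg G\le d_0$ and $\|G\|\le1$, such that
$$\widehat I(G^2)\ge c_2\qquad\text{and}\qquad|\widehat I(G^2F_jq)|\le C_2\delta\|q\| \tag{13}$$
for every $j\le d-r$ and every polynomial $q$ of degree at most $2d_0+\ell^2$. Define
$$\widehat C=\{z\in\mathcal Z:z\text{ is accepted}\}\oplus h^\beta.$$
Acceptance is a semialgebraic condition on the data by the Tarski–Seidenberg theorem, so it is measurable. The same applies to our other selection rules.

**Proposition 9.** For suitable $c_2$ and $C_2$, (12) implies $M\subset\widehat C\subset M\oplus Ch^\beta$.

*Proof. Coverage.* Given $x_0\in M$, take $z\in\mathcal Z$ with $|z-x_0|\le h^\beta$, so that $|\xi_0|\le\delta$. Take $G$ from Lemma 3 with $R=1$, and $F$ from Lemma 4.

Lemma 6(b) gives $I(G^2)\ge c$. Since $|GF_j|\le C\delta\langle\xi\rangle^*$ $\nu$-a.e., we also have $I(|G^2F_jq|)\le C\delta\|q\|$. By (12), condition (13) holds for a small $c_2$ and a large $C_2$, which we now fix. Thus $x_0\in\widehat C$.

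*Width.* Let $z$ be accepted, with witnesses $F$ and $G$. We show in three steps that $z$ is within $Ch^\beta$ of $M$.

*Step 1: find a nearby sheet.* By (12) and (13), $I(G^2)\ge c_2/2$. For a large constant $R$,
$$\int_{|\xi|>R}WG^2d\nu\le C/R\le c_2/4.$$
Since $I(1)\le C$, some $\xi_0\in\operatorname{supp}\nu$ has $|\xi_0|\le R$ and $|G(\xi_0)|\ge c$.

Take the chart at $\xi_0$, and let $H$ be the polynomial given by Lemma 3. Since $\|G\circ\Psi_1\|\ge|G(\xi_0)|$, we have
$$\|GH\|\le1,\qquad\|(GH)\circ\Psi_1\|\ge c,\qquad|GH|\le C\delta\langle\xi\rangle^*\quad\nu''\text{-a.e.}$$

*Step 2: $F$ nearly vanishes on this sheet.* Fix $j$ and put $p=F_j\circ\Psi_\ell$. This polynomial has degree at most $\ell^2$ and bounded norm. Use $q=H^2(p\circ u)$ in (13); it satisfies $\|q\|\le C\|p\|$. Write
$$G^2F_jq=(GH)^2(p\circ u)^2+(GH)^2(p\circ u)(F_j-p\circ u).$$
The last term is $O(\delta\|p\|\langle\xi\rangle^*)$ $\nu$-a.e. For $\nu'$ this follows from (6), and for $\nu''$ from the bound on $GH$.

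Let $S=I\big((GH)^2(p\circ u)^2\big)$. Both $I(G^2F_jq)$ and $I(|G^2F_jq|)$ then equal $S+O(\delta\|p\|)$. So (12) and (13) give $S\le C\delta\|p\|$. But $S\ge c\|p\|^2$ by Lemma 6(b). Hence
$$\|F_j\circ\Psi_\ell\|\le C\delta\qquad\text{for every }j. \tag{14}$$

*Step 3: the sheet passes close to $z$.* Let $\xi_*=\Psi(u_*)$ be a point of the rescaled sheet nearest to the origin. Then $|\xi_*|\le R$ and $|u_*|\le2R$. In particular $z+h\xi_*\in\Gamma\cap B(x_0,\rho)\subset M$.

By (14) and (6),
$$|F(\xi_*)|\le C\delta,\qquad\|DF(\xi_0)D\Psi(0)\|\le C\delta.$$
Also $DF(\xi_0)=J+O(h)$ and $D\Psi(u_*)=D\Psi(0)+O(h^\tau)$. So the restriction $J_T$ of $J$ to the tangent space at $\xi_*$ has norm at most $1/2$.

Let $J_N$ be the restriction of $J$ to the normal space. It is a square matrix, and $J_TJ_T^\top+J_NJ_N^\top=I$. Its singular values are therefore at least $\sqrt3/2$. The vector $\xi_*$ is normal to the sheet, so
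$$C\delta\ge|F(\xi_*)|\ge(\sqrt3/2-Ch)\,|\xi_*|.$$
Thus $\operatorname{dist}(z,M)\le h|\xi_*|\le Ch^\beta$. ∎

### 5.2 Removing the prior bound $\bar\sigma$

We count points in slabs, as is done for clutter noise in [8].

**Lemma 10.** There is a statistic $\bar\sigma\le\sigma_*$, with values in a deterministic set of size $O(\log n)$, such that with probability at least $1-n^{-\beta-1}$,
$$\sigma\le\bar\sigma\le C\max(\sigma,n_*^{-\beta/r}).$$

*Proof.* An *$s$-slab* is a rigid image of
$$\{(u,v)\in\mathbb R^r\times\mathbb R^{d-r}:|u|\le s^{1/\beta},\ |v-\pi(u)|\le C_3s\},$$
where $\pi$ is a polynomial map of degree at most $\ell$. Its volume is $Cs^{r/\beta+d-r}$. Let $Q$ be the law of $Y_1$, and $Q_n$ the empirical measure.

Slabs are defined by two polynomial inequalities of bounded degree, so they form a VC class. By the relative VC inequality [3, Theorem 7], with probability at least $1-n^{-\beta-1}$ every slab $E$ satisfies
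$$Q_n(E)\le2Q(E)+C/n_*,\qquad Q(E)\le2Q_n(E)+C/n_*. \tag{15}$$

Suppose $\sigma\le s\le c_3$, with $c_3$ small. Centre a slab at a point of $M$, and let $\pi$ be the Taylor polynomial of a sheet there. For large $C_3$, the slab contains $X+\sigma Z$ whenever $X$ lies on that sheet over $|u|\le s^{1/\beta}/2$ and $|Z|\le1/2$. Its probability is therefore at least $c_4s^{r/\beta}$.

Conversely, if $\sigma>0$, the bound $\mu(B(x,t))\le Ct^r$ shows that $Q$ has density at most $C\sigma^{r-d}$. So every $s$-slab has probability at most $C(s/\sigma)^{d-r}s^{r/\beta}$.

Consider the scales $s=2^jC_4n_*^{-\beta/r}\le c_3$, for $j\ge0$. Choose $C_4$ so that the additive terms in (15) are at most $c_4s^{r/\beta}/8$. Call $s$ *heavy* if some $s$-slab has $Q_n(E)\ge c_4s^{r/\beta}/4$. By (15), every scale $s\ge\sigma$ is heavy, and every heavy scale satisfies $\sigma\le C_5s$.

Let $\bar\sigma=\min(\sigma_*,C_5s)$ for the smallest heavy $s$, and $\bar\sigma=\sigma_*$ if there is none. Then $\bar\sigma\ge\sigma$. If $\sigma\le c_3/2$, the first scale that is at least $\sigma$ is heavy, which gives the upper bound. Otherwise $\bar\sigma\le\sigma_*\le C\sigma$. ∎

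**Proof of Theorem 1(a).** Construct $\widehat C$ with the $\bar\sigma$ of Lemma 10. Apply Proposition 7 to each of the $O(\log n)$ possible values of $\bar\sigma$ that are at least $\sigma$, and take a union bound. Proposition 9 and (4) complete the proof. ∎

## 6. The lower bound

We prove Theorem 1(b). In this section $h=h_n(\sigma)$ and $\Lambda=\Lambda(h,\sigma)$. Put $\gamma_0=1/(4\beta+2r)$ and $\gamma=\tau\gamma_0<1/4$. Write $\phi_\sigma$ for the $N(0,\sigma^2I)$ density in the relevant dimension.

We use hypersurfaces in $\mathbb R^{r+1}\subset\mathbb R^d$. The remaining coordinates are pure noise and can be ignored.

In each of three cases we construct measures whose supports are pairwise at least $ch^\beta$ apart. We then show that every rule for identifying the true measure errs with average probability at least $1/3$. This suffices, since an estimator with error below half the separation identifies it.

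Every hypersurface used is a $C^\beta$-bounded, $C^1$-small perturbation of one of two fixed smooth hypersurfaces, and its density is bounded above and below. All the measures therefore belong to $\mathcal P$ with $k=1$, under the hypothesis of Theorem 1(b).

### Case 1: $\Lambda\ge\gamma\log n$

We use a compact version of the oscillating manifolds of [8]. Let $N=\lceil6/(\gamma h)\rceil$, so that $N\log(1+\sigma^2N)\ge6\log n$.

For $v\in\mathbb S^r$, let $\vartheta(v)$ be the polar angle of $(v_1,v_2)$. Fix a smooth $\chi:[0,1]\to[0,1]$ that vanishes near $0$ and has $\chi(1)=1$. Let $\mu_\pm$ be the uniform law on
$$M_\pm=\Big\{\big(\tfrac12\pm N^{-\beta}\chi(v_1^2+v_2^2)\cos N\vartheta(v)\big)v:\ v\in\mathbb S^r\Big\}.$$
The two radial functions are uniformly Lipschitz and differ by $2N^{-\beta}$ at $v=e_1$. Hence $d_H(M_+,M_-)\ge ch^\beta$.

Let $R_\alpha$ be rotation by $\alpha$ in the first two coordinates. Then $R_{2\pi/N}$ preserves $\mu_+$, and $R_{\pi/N}$ maps $\mu_+$ to $\mu_-$. For a Borel set $E$, the function
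$$f(\alpha)=\int\!\!\int_E\phi_\sigma(y-R_\alpha x)\,dy\,d\mu_+(x)$$
is entire and has period $2\pi/N$.

For complex $\zeta$ we have $\int|\phi_\sigma(y-\zeta)|dy=e^{|\operatorname{Im}\zeta|^2/(2\sigma^2)}$. Also $|\operatorname{Im}R_{\alpha\pm it}x|\le\sinh t$ for real $\alpha$ and $|x|\le1$. With $t=\frac12\log(1+\sigma^2N)$,
$$\sinh^2t=\frac{\sigma^4N^2}{4(1+\sigma^2N)}\le\frac{\sigma^2Nt}2.$$
So $|f|\le e^{Nt/4}$ on the strip $|\operatorname{Im}\alpha|\le t$.

Shifting the contour bounds the Fourier coefficient of $f$ at frequency $jN\ne0$ by $e^{-(|j|-1/4)Nt}\le n^{-2|j|}$. Hence $|f(0)-f(\pi/N)|\le Cn^{-2}$, uniformly in $E$. The two laws of the whole sample are thus within $C/n$ in total variation. Every rule errs with average probability at least $1/2-o(1)$.

### Setup for Cases 2 and 3

Fix a smooth closed hypersurface $M_0\subset B(0,1/2)$ that coincides with $\{x_{r+1}=0\}$ inside $B(0,1/4)$. Let $\mu_0$ be its uniform law, with density $a_0$. Fix $\psi\in C_c^\infty((-\frac12,\frac12)^r)$ with $0\le\psi\le1=\psi(0)$.

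Put $\eta=h/A$, where $A$ is a new large constant. Consider functions
$$g(u)=\eta^\beta\sum_{j\in\mathbb Z^r}\lambda_j\psi(u/\eta-j),\qquad|\lambda_j|\le1,$$
supported in $\{|u|\le1/8\}$. Obtain $M_g$ and $\mu_g$ from $M_0$ and $\mu_0$ by moving $(u,0)$ to $(u,g(u))$. The slopes are small, so $d_H(M_g,M_{g'})\ge\frac12\|g-g'\|_\infty$.

### Case 2: $\sigma\le h^\beta$

We use an empty-cell argument, as in [10]. Here $\Lambda\le1$, so (2) gives $nh^r\le2e\log n$. There are at least $c\eta^{-r}\ge cn/\log n$ available lattice cells of side $\eta$. For large $A$, each has probability $a_0\eta^r\le\log n/(4n)$.

Choose the $\lambda_j$ independently and uniformly from $\{0,1\}$, and reveal the $X_i$ to the statistician. Let $V$ be the number of cells over which the graph contains no $X_i$. Then $\mathbb EV\ge cn^{1/2}/\log n$. The indicators of emptiness are negatively correlated, so $\operatorname{Var}V\le\mathbb EV$. Hence $V\to\infty$ in probability.

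Given the data, the coefficients of the empty cells remain independent and uniform. The probability of identifying $g$ is therefore at most $\mathbb E2^{-V}\to0$.

### Case 3: $\sigma>h^\beta$ and $\Lambda<\gamma\log n$

Equation (2) gives
$$nh^{2\beta+r}/\sigma^2\le2e^\Lambda\log n. \tag{16}$$
It follows that $h\le n^{-\gamma_0}$. Then $\log(1+\sigma^2/h)=h\Lambda\to0$, so $\sigma^2/h^2\le2\Lambda\le\log n$. In particular $\sigma\to0$.

Let $K=\lfloor\sigma^2/h^2\rfloor$. We take a $K$th finite difference of a bump:
$$g(u)=\eta^\beta\binom K{\lfloor K/2\rfloor}^{-1}\sum_{j=0}^K(-1)^j\binom Kj\psi(u/\eta-je_1).$$
It satisfies $\|g\|_\infty=\eta^\beta\le\sigma$ and $\|g\|_2^2\le(K+1)\eta^{2\beta+r}$.

The central binomial coefficient is at least $2^K/(K+1)$. Plancherel's theorem therefore gives
$$\|g*\phi_\sigma\|_2^2\le\eta^{2\beta+r}(K+1)^2\sup_t\,(\eta t/2)^{2K}e^{-\sigma^2t^2}\le\eta^{2\beta+r}(K+1)^2(4e)^{-K}\le\eta^{2\beta+r}e^{1-\Lambda}. \tag{17}$$
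We used $K\eta^2\le\sigma^2$, $(K+1)^2\le4^K$ and $\Lambda\le K+1$.

Let $p_g$ be the density of $\mu_g*\phi_\sigma$, and write $y=(y',y'')\in\mathbb R^r\times\mathbb R$. With $w=\mathbf 1_{\{|u|<1/4\}}*\phi_\sigma$, we have $p_0(y)\ge a_0\phi_\sigma(y'')w(y')$. The generating function of the Hermite polynomials gives
$$p_g(y)-p_0(y)=a_0\phi_\sigma(y'')\sum_{j\ge1}\frac{\mathrm{He}_j(y''/\sigma)}{j!\,\sigma^j}\,(g^j*\phi_\sigma)(y').$$
By orthogonality,
$$\chi^2(p_g,p_0)\le a_0\sum_{j\ge1}\frac1{j!\,\sigma^{2j}}\int\frac{(g^j*\phi_\sigma)^2}{w}\,dy'.$$

Cauchy–Schwarz gives $(g^j*\phi_\sigma)^2\le w\,(g^{2j}*\phi_\sigma)$. So the terms with $j\ge2$ sum to at most $C\|g\|_2^2\eta^{2\beta}/\sigma^4$.

For $j=1$, on $\{|y'|\le3/16\}$ we use $w\ge1/2$ and (17). On the complement, the same Cauchy–Schwarz bound shows that the integral is at most $\|g\|_2^2\,\mathbb P(\sigma|Z|>1/16)\le C\sigma^2\|g\|_2^2$. Altogether,
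$$\chi^2(p_g,p_0)\le C\,\frac{\eta^{2\beta+r}}{\sigma^2}\Big[e^{-\Lambda}+(K+1)\Big(\sigma^2+\frac{h^{2\beta}}{\sigma^2}\Big)\Big].$$

The bracket is at most $Ce^{-\Lambda}$. If $\sigma\le h$, this holds because $K\le1$, $\Lambda\le1$ and $h^\beta<\sigma$. If $\sigma>h$, its second term is at most
$$C(\log n)^2h^{2\tau}\le n^{-\gamma}\le e^{-\Lambda}.$$
Hence, by (16),
$$n\,\mathrm{KL}(p_g,p_0)\le n\chi^2(p_g,p_0)\le CA^{-2\beta-r}\log n.$$

The same bound holds for every lattice translate of $g$ supported in $\{|u|\le1/8\}$. There are at least $c/((K+1)\eta)\ge n^{\gamma_0/2}$ such translates with disjoint supports. By Fano's inequality, every rule for identifying the translate errs with average probability at least
$$1-\frac{CA^{-2\beta-r}\log n+\log2}{(\gamma_0/2)\log n}.$$
This exceeds $1/2$ for large $A$.

The three cases are exhaustive, so Theorem 1(b) is proved. ∎

## 7. Unbounded filaments: proof of Theorem 2

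Take $\bar\sigma=\sigma$, $\mathcal S=\{\sigma\}$ and $h=A(\log n)^{-1/2}$. Replace $\kappa$ by the entire function
$$\kappa(\xi)=\frac1{1+\xi\cdot\xi}\Big(1-\frac{\cos(2\sqrt{\xi\cdot\xi})}{\cosh2}\Big).$$
Now (7) holds on all of $\mathbb R^d$.

The functions $\kappa$ and $\xi_j^2\kappa$ have exponential type and are bounded on $\mathbb R^d$. By the Phragmén–Lindelöf principle, they are $O(e^{C|w|})$ at $\xi+w$ for all real $\xi$. So the proof of Lemma 5 applies to all real $\xi$, with $\omega(w)=e^{|w|}$.

The law of $Z+iZ'$ is invariant under multiplication by $e^{i\alpha}$. By the mean value property, $U_\sigma(P;Y_1)$ is unbiased for $I(P)$.

The bound (5) still holds for $z$ in the unit ball. Charts at points with $|\xi_0|>1/(2h)$ were used only for the pointwise bound in Lemma 6(a). At such points $W|P|\le C\delta\|P\|$ holds directly from (7), so that lemma remains valid.

We have $\omega(\zeta)^p\le e^{p\sigma V/h}\le e^{p^2\sigma^2/h^2}e^{V^2/4}$. So (11) holds with $\Lambda=\sigma^2/h^2$. For large $A$ we get $e^{C\Lambda}\le n^{1/2}$, while the powers of $1/h$ in (11) are powers of $\log n$.

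The median-of-means argument therefore gives (12) for $\widehat I=\widehat I_\sigma$, with probability at least $1-n^{-\beta}$. The proof of Proposition 9 now applies, with coverage for $x_0\in M\cap B(0,1)$. ∎
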